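\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\CH}{\widehat{CH}}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar\partial}

\begin{document}
\title{\bf The arithmetic standard conjectures\\ for flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=G/P$ denote a flag variety of a Chevalley group over $\Z$, with relative dimension $d\ge1$. Give an ample line bundle on $X$ its standard invariant metric, and let $\ell$ denote its class in the real arithmetic Chow ring. We prove the following for $0\le 2p\le d+1$.
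\begin{enumerate}
\item Multiplication by $\ell^{d+1-2p}$ is a bijection from codimension $p$ to codimension $d+1-p$.
\item The form $(-1)^p\deg(\ell^{d+1-2p}x^2)$ is positive definite on the classes $x$ of codimension $p$ that are killed by $\ell^{d+2-2p}$.
\end{enumerate}
These are the arithmetic hard Lefschetz and Hodge index conjectures of Gillet and Soul\'e for $X$. We also prove them with the power of $\ell$ replaced by a product of different classes. The main tool is a change of decomposition resembling the split decomposition of a Leonard pair. It shows that the Lefschetz classes with positive curvature form a convex cone, and it gives a norm estimate that does not degenerate at the boundary of this cone. An induction over Bott--Samelson schemes completes the proof.
\end{abstract}

\section{The arithmetic standard conjectures}

In this paper $G$ is a simply connected semisimple Chevalley group over $\Z$, with Borel subgroup $B$ and Weyl group $W$. A {\it flag variety} is a scheme $G/P$, where $P$ is a proper parabolic subgroup containing $B$. We will study the following property.

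\begin{definition}\label{def:lef} \cite{GS2}
Let $X$ denote a smooth projective scheme over $\Z$ of relative dimension $d$, with real arithmetic Chow ring $\CH^*(X)_\R$ and arithmetic degree $\deg$. A class $\ell\in\CH^1(X)_\R$ is called {\it Lefschetz} whenever (i), (ii) hold for $0\le2p\le d+1$ and $r=d+1-2p$.
\begin{enumerate}
\item The map $\ell^r:\CH^p(X)_\R\to\CH^{d+1-p}(X)_\R$ is a bijection.
\item If $0\ne x\in\CH^p(X)_\R$ and $\ell^{r+1}x=0$, then $(-1)^p\deg(\ell^rx^2)>0$.
\end{enumerate}
\end{definition}

For example, take $X=\mathbb P^1$ and let $\ell$ be the class of $\mathcal O(1)$ with the Fubini--Study metric. For $p=0$ the conditions follow from $\deg\ell^2=1/2$. For $p=1$ they amount to the Hodge index theorem for this arithmetic surface.

This example belongs to a large family. A dominant weight $\lambda$ gives a line bundle $\cL_\lambda$ on $G/B$, and a weight section $s_1$ that generates $\cL_\lambda$ on the opposite big cell. The translates $s_w$ $(w\in W)$ of $s_1$ are the {\it extremal sections}. The {\it standard metric} on $\cL_\lambda$ is the one that is invariant under the compact form of $G$ and gives $s_1$ norm $1$ at the base point. It is pulled back from a Fubini--Study metric for which the $s_w$ are unit coordinates. Hence its curvature is semipositive and $\|s_w\|\le1$. We write $\hat\lambda$ for the resulting arithmetic Chern class. Each ample line bundle on $G/P$ comes from some $\cL_\lambda$, and we use the same terms for it. Our main result is the following.

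\begin{theorem}\label{thm:main}
On every flag variety, the class of every ample line bundle with its standard metric is Lefschetz.
\end{theorem}

We will prove a stronger statement.

\begin{theorem}\label{thm:main2}
Let $X=G/P$ denote a flag variety of relative dimension $d$, and let $r=d+1-2p$ with $p,r\ge0$. Let $\ell_0,\ldots,\ell_r$ denote the classes of ample hermitian line bundles with positive curvature. Assume that each bundle satisfies one of the following:
\begin{enumerate}
\item its norm is everywhere at most the standard norm;
\item its extremal sections have norm at most $1$, and $G$ has no factor of type $G_2$.
\end{enumerate}
Put $\Omega=\ell_1\cdots\ell_r$. Then $\Omega:\CH^p(X)_\R\to\CH^{d+1-p}(X)_\R$ is a bijection, and $(-1)^p\deg(\Omega x^2)>0$ for all nonzero $x\in\CH^p(X)_\R$ such that $\ell_0\Omega x=0$.
\end{theorem}

Some history will put these results in context. Gillet and Soul\'e \cite{GS2} proposed Definition \ref{def:lef} as the arithmetic form of Grothendieck's standard conjectures. It is expected to hold for all arithmetically ample bundles; see \cite{KT}. Arithmetic surfaces were treated by Faltings \cite{Fa} and Hriljac \cite{Hr}, and the Hodge index inequality in codimension one by Moriwaki \cite{Mo}. K\"unnemann \cite{Ku} reduced the problem to Arakelov Chow groups and settled it for projective space. K\"unnemann and Maillot \cite{KM} and Takeda \cite{Ta} obtained the conjectures for cellular varieties after the metric is multiplied by a sufficiently small constant.

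The closest earlier result is due to Kresch and Tamvakis \cite{KT}, who proved Theorem \ref{thm:main} for the Grassmannians of lines. They note that their criterion does not suffice for more general Grassmannians. Their proof needs an estimate for Racah polynomials, and a sharper estimate that they conjectured was proved by Caughman and Terada \cite{CT} using Leonard pairs.

Our main tool has an analogue in Terwilliger's study of Leonard pairs \cite{Ter}. There, two operators determine four mutually opposite flags, and any two of the flags determine a decomposition. Replacing one flag and keeping the other changes the decomposition in a triangular way. Thus one can compute in a {\it split} decomposition, built from one flag of each operator, and carry the answer back. The flags of kernels and images of Lefschetz operators behave similarly.

Several other steps have finite-dimensional models. The passage to mixed relations is due in that setting to Cattani \cite{Cat}, and convexity to Kashiwara and Kawai \cite{KK}. Section 6 plays the role of the theorem of Cattani and Kaplan \cite{CK} and of the decomposition theorem in \cite{AHL}. Arithmetic Chow rings have infinite dimension, so we give direct proofs. Induction by restriction to divisors, followed by deformation, goes back to \cite{McM,dCM}, and Elias and Williamson \cite{EW} used it with Bott--Samelson modules.

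The paper is organized as follows. Sections 2--5 attach to each class $\ell$ with positive curvature a real number $\mu(\ell)$, whose positivity implies that $\ell$ is Lefschetz. We show that $\mu$ is concave. Sections 6--8 describe how $\mu$ behaves under birational morphisms, fibrations and blow-ups. Section 9 contains the induction, and Section 10 the proofs of the main theorems.

\section{Arithmetic Chow rings}

It is convenient to work over $O=\Z[\sqrt{-1}]$, with a fixed embedding in $\C$. Forms and metrics on $X(\C)$ are then not required to be invariant under complex conjugation. We return to $\Z$ in Section 10.

\begin{definition}
By a {\it Tate scheme} we mean a smooth projective $O$-scheme $X$, with geometrically connected fibres, such that the cycle map $CH^*(X)\otimes\R\to H^*(X(\C),\R)$ is bijective. We let $d$ denote its relative dimension, and write
\[
n=d+1,\qquad A^p=A^p(X)=\CH^p(X)_\R,\qquad H^p=H^p(X)=H^{2p}(X(\C),\R).
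\]
\end{definition}

Each $G/P$ is a Tate scheme by the Bruhat decomposition. A projective bundle over a Tate scheme is a Tate scheme. In Sections 2--6, $X$ denotes a Tate scheme.

We recall some facts from \cite{GS1,GS2,BGS}. The sum $A=\bigoplus_{p=0}^nA^p$ is a commutative graded $\R$-algebra, contravariant in $X$. Each $x\in A^p$ has a closed real $(p,p)$-form $\omega(x)$, and $\omega$ is multiplicative. We write $[x]\in H^p$ for the class of $\omega(x)$, and call $x$ a {\it lift} of $[x]$. A real $(p-1,p-1)$-form $\eta$ gives a class $a(\eta)\in A^p$, which depends only on $\eta$ modulo the images of $\partial$ and $\db$. With $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$ we have
\[
\omega(a(\eta))=dd^c\eta,\qquad a(\eta)x=a(\eta\,\omega(x)),\qquad \deg a(\eta)=\int\eta,
\]
the last when $p=n$. Put $\ve=a(1)$, so that $\ve^2=0$.

Since $X$ is a Tate scheme, $x\mapsto[x]$ is onto and its kernel is the image of $a$. By the $\partial\db$-lemma, $\omega(x)=0$ if and only if $x=a(\eta)$ with $\eta$ closed. For closed $\eta$, pairing with lifts shows that $a(\eta)=0$ if and only if $\eta$ is exact. Therefore the chain
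\begin{equation}\label{eq:filt}
0\subseteq\ker\omega\subseteq\operatorname{im}a\subseteq A^p
\end{equation}
has successive quotients $H^{p-1}$, the exact real $(p,p)$-forms, and $H^p$.

Suppose a hermitian line bundle $\bar\cL$ has a section $s$ with divisor $\sum m_jD_j$, where the $D_j$ are Tate schemes. Then for $y\in A^d$,
\begin{equation}\label{eq:div}
\deg(\hat c_1(\bar\cL)\,y)=\sum_jm_j\deg(y|_{D_j})-\int\log\|s\|^2\,\omega(y).
\end{equation}

Let $A^1_+$ denote the set of $\ell\in A^1$ such that $\omega(\ell)$ is a K\"ahler form. If $d=0$ we take $A^1_+=A^1=\R\ve$.

\begin{lemma}\label{lem:gen}
If $H^1$ generates the cohomology ring, then $A^1$ generates $A$.
\end{lemma}

\begin{proof}
It suffices to obtain the classes $a(\eta)$. In a chart, the products of the forms $dd^c|z|^2$, with $z$ linear, span the real $(k,k)$-forms at each point. By a partition of unity, $\eta$ is a finite sum of forms $f_0\,dd^cf_1\cdots dd^cf_k$ with $f_0,\ldots,f_k$ smooth real functions. The image of this form under $a$ is $a(f_0)a(f_1)\cdots a(f_k)$.
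\end{proof}

\section{Products of K\"ahler forms}

We will use the mixed form of the classical theorems.

\begin{theorem}\label{thm:tim}
Let $j+k\le d$, let $\theta$ denote a product of $d-j-k$ K\"ahler forms, and let $\omega_0$ denote a K\"ahler form.
\begin{enumerate}
\item {\rm\cite{Ti}} At each point, multiplication by $\theta$ is a bijection from type $(j,k)$ to type $(d-k,d-j)$. If $\xi\ne0$ has type $(j,k)$ and $\xi\omega_0\theta=0$, then
\[
\sqrt{-1}^{\,j-k}(-1)^{(j+k)(j+k-1)/2}\,\xi\,\bar\xi\,\theta>0.
\]
\item {\rm\cite{DN,Cat}} Multiplication by $\theta$ is a bijection $H^{j,k}\to H^{d-k,d-j}$.
\end{enumerate}
\end{theorem}

The next lemma is a variant of the main analytic step in \cite{DN}.

\begin{lemma}\label{lem:exact}
Let $\theta$ denote a product of $d-1-j-k\ge0$ K\"ahler forms. Then multiplication by $\theta$ is a bijection from the $\partial\db$-exact forms of type $(j+1,k+1)$ to those of type $(d-k,d-j)$.
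\end{lemma}

\begin{proof}
We may assume that $j,k\ge0$ and that $\theta=\omega_1\theta'$ has at least one factor. Let $\gamma$ be $\partial\db$-exact with $\gamma\theta=0$. By Stokes' theorem $\int\gamma\bar\gamma\theta'=0$, so $\gamma=0$ by Theorem \ref{thm:tim}(i). This proves injectivity.

Let $S$ denote the operator $\theta\,\partial\db$ on $(j,k)$-forms. Let $D(\zeta,\zeta')=\partial\zeta+\db\zeta'$, with values in the $(j,k)$-forms, so that $SD=0$. The symbol of $S$ at a nonzero $(1,0)$-covector $\xi$ is a nonzero multiple of $u\mapsto\theta\xi\bar\xi u$. If this kills $u$, then $\theta u$ vanishes on the hyperplane $\ker\xi$. By Theorem \ref{thm:tim}(i) in dimension $d-1$, so does $u$. Hence $u$ is in the image of the symbol of $D$.

It follows that $S^*S+(DD^*)^2$ is elliptic. Every smooth $(j,k)$-form is therefore a sum of an element of $\operatorname{im}S^*$ and an element of $\ker S$, and so $\operatorname{im}S^*=(\ker S)^\perp$. The transpose of $S$ under the wedge pairing is $\pm\theta\,\partial\db$ on $(k,j)$-forms. Its image is thus the annihilator of $\ker S$. By injectivity $\ker S=\ker\partial\db$, so this annihilator contains every $\partial\db$-exact form. Exchanging $j$ and $k$ gives surjectivity.
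\end{proof}

\begin{lemma}\label{lem:energy}
Let $\theta$ denote a product of $n-2p\ge0$ K\"ahler forms, and let $\omega_0$ denote a K\"ahler form. Let $\eta$ denote a real $(p-1,p-1)$-form with $(dd^c\eta)\,\omega_0\theta=0$. Then $(-1)^p\int\eta\,(dd^c\eta)\,\theta\ge0$, with equality only if $dd^c\eta=0$.
\end{lemma}

\begin{proof}
The form $(\partial\eta)\,\omega_0\theta$ is $\partial$-exact and $\db$-closed, and hence $\partial\db$-exact. By Lemma \ref{lem:exact} with $(j,k)=(p-1,p-2)$, there is a form $\xi=\partial\eta-\partial\db\zeta$ of type $(p,p-1)$ such that $\xi\omega_0\theta=0$. By Stokes' theorem,
\[
(-1)^p\int\eta\,(dd^c\eta)\,\theta=\frac{\sqrt{-1}\,(-1)^{p-1}}{2\pi}\int\xi\,\bar\xi\,\theta.
\]
By Theorem \ref{thm:tim}(i) this is positive unless $\xi=0$. In that case $\db\partial\eta=\db\xi=0$.
\end{proof}

\section{Opposite flags and the split decomposition}

In this section $r=n-2p\ge0$ and $\Omega=\ell_1\cdots\ell_r$ with $\ell_i\in A^1_+$. We call $\Omega$ a {\it product for degree $p$}, and write $\theta=\omega(\Omega)$.

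Pick $\ell_0\in A^1_+$. The space $H^p$ has a flag of images $[\ell_0]^jH^{p-j}$ and a flag of kernels $\ker([\ell_0]^{j-1}\theta)$, for $j\ge1$. By Theorem \ref{thm:tim}(ii) the $j$th members are complementary, so the two flags are opposite. When all the $\ell_i$ agree, they give the Lefschetz decomposition. In general they give a {\it split decomposition}, which has the same flag of images. Its first component is
\[
\Pi_\Omega=\{u\in H^p:\theta u=0\}.
\]

By Lemma \ref{lem:exact}, each $u\in\Pi_\Omega$ has a lift $\tilde u$ with $\omega(\tilde u)\theta=0$, and the form $\omega(\tilde u)$ is unique. We call $\tilde u$ a {\it harmonic lift}. Observe that $\Omega\tilde u$ is orthogonal to the image of $a$.

\begin{definition}\label{def:q}
For $u,u'\in\Pi_\Omega$ define
\[
q_\Omega(u,u')=(-1)^p\deg(\Omega\,x\,\tilde u'),
\]
where $x$ is any lift of $u$ and $\tilde u'$ is a harmonic lift of $u'$. We abbreviate $q_\Omega(u)=q_\Omega(u,u)$.
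\end{definition}

The value does not depend on $x$. Taking $x$ harmonic, we see that $q_\Omega$ is well defined and symmetric. Replacing $\ell_1$ by $\ell_1+c\ve$ leaves $\Pi_\Omega$ unchanged, and adds to $q_\Omega$ the form
\begin{equation}\label{eq:shift}
c\,(-1)^p\int u\,u'\,[\ell_2]\cdots[\ell_r].
\end{equation}
For $c>0$ this form is positive definite, by Theorem \ref{thm:tim}(i) applied to $\omega(\tilde u)$.

\begin{lemma}\label{lem:HL}
Each $u$ in the radical of $q_\Omega$ has a lift $x$ with $\Omega x=0$. If $q_\Omega$ is nondegenerate, then $\Omega:A^p\to A^{n-p}$ is a bijection.
\end{lemma}

\begin{proof}
We have $\Omega\tilde u=a(\beta)$ with $\beta$ closed. If $u$ is in the radical, then $\beta$ is orthogonal to $\Pi_\Omega$. By Poincar\'e duality $\beta$ is cohomologous to $\theta\eta$ for a closed form $\eta$. Take $x=\tilde u-a(\eta)$.

Assume that $q_\Omega$ is nondegenerate and $\Omega x=0$. Then $x$ is a harmonic lift of an element of the radical, so $\omega(x)=0$. Thus $x=a(\eta)$ with $\eta$ closed and $\theta\eta$ exact. By Theorem \ref{thm:tim}(ii), $x=0$. So $\Omega$ is injective. It respects (\ref{eq:filt}), and is bijective on the middle quotient by Lemma \ref{lem:exact}. The two outer quotients have the same total dimension for $A^p$ as for $A^{n-p}$. Hence $\Omega$ has index zero, and is bijective.
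\end{proof}

We now pass from the kernel of $\ell_0\Omega$ to the split decomposition. Only two adjacent components appear.

\begin{lemma}\label{lem:split}
Let $\ell_0\in A^1_+$ and $x\in A^p$ satisfy $\ell_0\Omega x=0$. Then $[x]=u+[\ell_0]v$ with $u\in\Pi_\Omega$ and $v\in\Pi_{\ell_0^2\Omega}\subseteq H^{p-1}$. Moreover
\[
(-1)^p\deg(\Omega x^2)=q_\Omega(u)+q_{\ell_0^2\Omega}(v)+e,\qquad e\ge0.
\]
If $u$, $v$, $e$ all vanish, then $x=0$.
\end{lemma}

\begin{proof}
Put $\omega_0=\omega(\ell_0)$. By Theorem \ref{thm:tim}(ii) there is $v\in H^{p-1}$ with $\omega_0\theta v=\theta[x]$. Then $\omega_0^2\theta v=0$, and $u=[x]-[\ell_0]v$ lies in $\Pi_\Omega$. Choose harmonic lifts $\tilde u,\tilde v$, and write
\[
x-\ell_0\tilde v=\tilde u+a(\eta).
\]
Applying $\omega$ and multiplying by $\omega_0\theta$, we get $(dd^c\eta)\omega_0\theta=0$. Now square the displayed equation, multiply by $(-1)^p\Omega$, and take degrees. The cross terms vanish on both sides. The formula follows with $e=(-1)^p\int\eta(dd^c\eta)\theta$, and $e\ge0$ by Lemma \ref{lem:energy}.

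Suppose $u,v,e$ vanish. Then $\omega(x)=0$, so $x=a(\eta')$ with $\eta'$ closed and $\omega_0\theta\eta'$ exact. Theorem \ref{thm:tim}(ii) gives $x=0$.
\end{proof}

\section{The scalar $\mu$}

\begin{definition}
Let $\ell\in A^1_+$ and $r=n-2p\ge1$. On $\Pi_{\ell^r}$ consider the positive definite form
\[
b(u,u')=(-1)^p\int u\,u'\,[\ell]^{r-1}.
\]
The eigenvalues of $q_{\ell^r}$ relative to $rb$ are called the {\it eigenvalues of $\ell$ in degree $p$}. Let $\mu(\ell)$ denote the least eigenvalue of $\ell$, over all degrees.
\end{definition}

By (\ref{eq:shift}) we have $\mu(\ell+c\ve)=\mu(\ell)+c$. By Lemma \ref{lem:HL}, an eigenvector with eigenvalue $\kappa$ has a lift $x$ such that
\begin{equation}\label{eq:eig}
(\ell-\kappa\ve)^rx=0.
\end{equation}

\begin{theorem}\label{thm:mix}
Let $\ell_0,\ldots,\ell_r\in A^1_+$ satisfy $\mu(\ell_i)>0$, where $r=n-2p$, and put $\Omega=\ell_1\cdots\ell_r$. Then $q_\Omega$ is positive definite, and $\Omega:A^p\to A^{n-p}$ is a bijection. Moreover $(-1)^p\deg(\Omega x^2)>0$ for all nonzero $x\in A^p$ with $\ell_0\Omega x=0$.
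\end{theorem}

\begin{proof}
Let $\mathcal F$ denote a finite set of classes in $A^1_+$ with $\mu>0$. By Lemmas \ref{lem:HL} and \ref{lem:split}, it suffices to show that $q_\Omega$ is positive definite for all products $\Omega$ of members of $\mathcal F$, in all degrees.

Suppose not. Add the same multiple $c\ve$, $c\ge0$, to each member of $\mathcal F$. By (\ref{eq:shift}) we can choose $c$ so that all the forms are positive semidefinite and at least one is degenerate. Rename the shifted classes. Choose a degenerate $\Omega=\ell_1\cdots\ell_r$ with $p$ minimal and, subject to this, with as many factors equal to $\ell_1$ as possible. Since $\mu(\ell_1)>0$, not all factors equal $\ell_1$. Say $\ell_2\ne\ell_1$, and write $\Omega=\ell_1\ell_2\Omega'$.

By Lemma \ref{lem:HL} there is $x\in A^p$ with $\Omega x=0$ and $[x]\ne0$. We apply Lemma \ref{lem:split} twice, both times with $\ell_0=\ell_2$. Applied to $\ell_1x\in A^{p+1}$ and the product $\Omega'$, it gives
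\[
(-1)^{p+1}\deg(\ell_1^2\Omega'x^2)\ge0.
\]
Applied to $x$ and the product $\ell_1^2\Omega'$, it gives $[x]=u+[\ell_2]v$ and
\[
(-1)^p\deg(\ell_1^2\Omega'x^2)=q_{\ell_1^2\Omega'}(u)+q_{\ell_2^2\ell_1^2\Omega'}(v)+e.
\]
The three terms on the right are nonnegative, so they all vanish. The minimality of $p$ forces $v=0$. Hence $u\ne0$ and $q_{\ell_1^2\Omega'}$ is degenerate. This contradicts the choice of $\Omega$.
\end{proof}

\begin{definition}
Let $\ell\in A^1_+$ and put $\ell_*=\ell-\mu(\ell)\ve$. Using (\ref{eq:eig}), choose $p$ and $x\in A^p$ with $r=n-2p\ge1$, $\ell_*^rx=0$ and $b([x],[x])=1$. The linear map
\[
\Lambda(m)=(-1)^p\deg(m\,\ell_*^{r-1}x^2)\qquad(m\in A^1)
\]
is called a {\it supporting functional} at $\ell$.
\end{definition}

\begin{lemma}\label{lem:supp}
A supporting functional $\Lambda$ at $\ell$ has the following properties.
\begin{enumerate}
\item $\Lambda(a(f))=\int f\,\mathfrak m$, where $\mathfrak m$ is a smooth nonnegative top form of mass $1$.
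\item $\Lambda(\ell)=\mu(\ell)$, and $\Lambda(m)\ge\mu(m)$ for all $m\in A^1_+$.
\item In the setting of {\rm(\ref{eq:div})}, assume that $\|s\|\le1$ and $\mu(\ell|_{D_j})>\mu(\ell)$ for all $j$. Then $\Lambda(\hat c_1(\bar\cL))\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\mathfrak m=(-1)^p\omega(x)^2\omega(\ell)^{r-1}$ and use Theorem \ref{thm:tim}(i).

(ii) The first assertion holds since $\Lambda(\ell_*)=0$ and $\Lambda(\ve)=1$. For the second, we may assume $\mu(m)=0$. Apply Theorem \ref{thm:mix} to $m+c\ve$ and $\ell_*+c\ve$, and let $c\to0^+$. This shows that $q_\Omega$ is positive semidefinite for all products of $m$ and $\ell_*$. Lemma \ref{lem:split}, with $\Omega=m\ell_*^{r-1}$ and $\ell_0=\ell_*$, gives $\Lambda(m)\ge0$.

(iii) Apply (\ref{eq:div}) to $y=(-1)^p\ell_*^{r-1}x^2$. We have $\mu(\ell_*|_{D_j})>0$ and $\ell_*^rx=0$, so $\deg(y|_{D_j})\ge0$ by Theorem \ref{thm:mix}. The integral term is nonnegative by (i).
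\end{proof}

Thus $\mu$ is the minimum of a family of linear maps. In particular, it is concave and positively homogeneous.

\begin{definition}
A class $\nu\in A^1$ is called {\it semi-Lefschetz} whenever $\omega(\nu)\ge0$ and $\Lambda(\nu)\ge0$ for every supporting functional $\Lambda$, at every point of $A^1_+$.
\end{definition}

\begin{lemma}\label{lem:semi}
The semi-Lefschetz classes form a convex cone containing $\ve$. Moreover the following hold.
\begin{enumerate}
\item A class $\ell\in A^1_+$ is semi-Lefschetz if and only if $\mu(\ell)\ge0$. For $\ell\in A^1_+$ and semi-Lefschetz $\nu$ we have $\mu(\ell+\nu)\ge\mu(\ell)$.
\item Let $\omega(\nu)\ge0$ and $h\in A^1$. Assume that $\nu+th$ is semi-Lefschetz for small $t>0$, or that $h\in A^1_+$ and $\liminf_{t\to0^+}\mu(\nu+th)\ge0$. Then $\nu$ is semi-Lefschetz.
\item If $\nu$ is semi-Lefschetz, $f\ge0$, and $\omega(\nu+a(f))\ge0$, then $\nu+a(f)$ is semi-Lefschetz.
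\end{enumerate}
\end{lemma}

\begin{proof}
Evaluate supporting functionals, using Lemma \ref{lem:supp}(i), (ii).
\end{proof}

\section{The Hodge norm and birational morphisms}

Let $\ell\in A^1_+$ with $\mu(\ell)>0$. By Theorem \ref{thm:mix}, each $x\in A$ has a unique expression
\[
x=\sum_{2p\le n}\ \sum_{j=0}^{n-2p}\ell^jx_{pj},\qquad x_{pj}\in A^p,\quad\ell^{n-2p+1}x_{pj}=0.
\]
Define the {\it Hodge norm} by $\|x\|^2=\sum(-1)^p\deg(\ell^{n-2p}x_{pj}^2)$. It comes from an inner product. From the definition, $\|\ell x\|\le\|x\|$, and $\ell^j$ is isometric on $A^p$ for $0\le j\le n-2p$. Also
\begin{equation}\label{eq:dual}
\|x\|=\max\{\deg(xy):\|y\|\le1\}.
\end{equation}

We estimate multiplication in this norm by comparing the Lefschetz decomposition with a split decomposition.

\begin{lemma}\label{lem:tri}
Let $\Omega$ denote a product for degree $p$ of classes with $\mu>0$, and put $r=n-2p$. Assume that $\|(\ell\Omega-\ell^{r+1})x\|\le\frac12\|x\|$ for all $x\in A^p$. Then $(-1)^p\deg(\Omega x^2)\ge-\frac92\|x\|^2$ for all $x\in A^p$.
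\end{lemma}

\begin{proof}
By Theorem \ref{thm:mix} we can write $x=x_0+\ell y$ with $\ell\Omega x_0=0$ and $y\in A^{p-1}$. Then
\[
\|y\|=\|\ell^{r+2}y\|\le\|\ell^2\Omega y\|+\tfrac12\|y\|,\qquad
\|\ell^2\Omega y\|=\|\ell\Omega x\|\le\tfrac32\|x\|.
\]
So $\|y\|\le3\|x\|$. We have $\deg(\Omega x^2)=\deg(\Omega x_0^2)+\deg(\ell\Omega x\,y)$, and $(-1)^p\deg(\Omega x_0^2)\ge0$ by Theorem \ref{thm:mix}. The result follows from (\ref{eq:dual}).
\end{proof}

\begin{theorem}\label{thm:norm}
Assume that $\ell+m$ and $\ell-m$ lie in $A^1_+$ and have $\mu>0$. Then $\|mx\|\le30^n\|x\|$ for all $x\in A$, in the Hodge norm of $\ell$.
\end{theorem}

\begin{proof}
By concavity, $\mu(\ell+\delta m)>0$ for $|\delta|\le1$. Let $M_p\le\infty$ denote the norm of $m:A^p\to A^{p+1}$. By (\ref{eq:dual}), $M_p=M_{n-1-p}$. Fix $p\ge0$ with $r=n-2p\ge1$, and assume that $M_{p-1}=M_{n-p}\le C$ with $C\ge1$. Since $M_{-1}=0$, it suffices to show $M_p\le30C$. Let $x\in A^p$.

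First take $\Omega=(\ell\pm\delta m)\ell^{r-1}$ with $\delta=1/(2C)$. Lemma \ref{lem:tri} applies because $\|m\ell^rx\|\le C\|x\|$. Using both signs, we get $|\deg(m\ell^{r-1}x^2)|\le11C\|x\|^2$. By polarization and (\ref{eq:dual}),
\begin{equation}\label{eq:first}
\|\ell^{r-1}mx\|\le11C\|x\|.
\end{equation}
This settles the case $r=1$.

Assume $r\ge2$. Write $mx=u+\ell v$ with $\ell^{r-1}u=0$ and $v\in A^p$. Then $\|v\|=\|\ell^rv\|\le11C\|x\|$ by (\ref{eq:first}). Therefore
\[
(-1)^p\deg(m^2\ell^{r-2}x^2)=-\|u\|^2+(-1)^p\deg(\ell^rv^2)\le-\|u\|^2+121C^2\|x\|^2.
\]
Now take $\Omega=(\ell+\delta m)^2\ell^{r-2}$ with $\delta=1/(8C)$. By (\ref{eq:first}),
\[
\|(\ell\Omega-\ell^{r+1})x\|\le(2\delta C+11\delta^2C^2)\|x\|\le\tfrac12\|x\|.
\]
So Lemma \ref{lem:tri} applies again. Expanding $\Omega$, we obtain
\[
-\tfrac92\|x\|^2\le\left(1+\tfrac{11}4+\tfrac{121}{64}\right)\|x\|^2-\delta^2\|u\|^2.
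\]
Thus $\|u\|^2\le650C^2\|x\|^2$, and $\|mx\|^2=\|u\|^2+\|v\|^2\le900C^2\|x\|^2$.
\end{proof}

\begin{theorem}\label{thm:down}
Let $\pi:Z\to Y$ denote a birational morphism of Tate schemes, and assume that $H^1(Y)$ generates the cohomology of $Y$. Let $\mathcal C$ denote the set of $\nu\in A^1(Y)$ such that $\omega(\nu)\ge0$ and $\pi^*\nu$ is semi-Lefschetz. Assume that $\mathcal C$ meets $A^1_+(Y)$, and that its image spans $H^1(Y)$. Then every element of $\mathcal C$ is semi-Lefschetz.
\end{theorem}

\begin{proof}
We may assume $d\ge1$. Since $A^n(Y)$ is the image of $a$, the map $\pi^*$ preserves degrees. We omit it from the notation.

Choose $\nu_1,\ldots,\nu_k\in\mathcal C$ whose classes span $H^1(Y)$ and whose sum is in $A^1_+(Y)$. Let $\nu\in\mathcal C$ and $c_0>0$, and put $\ell'=\nu+c_0\sum\nu_j$. By Lemma \ref{lem:semi} it suffices to show $\mu(\ell')\ge0$. Suppose that $c=-\mu(\ell')>0$, and put $\ell=\ell'+c\ve$. By (\ref{eq:eig}) there is $x\in A^p(Y)$ with $\ell^rx=0$ and $[x]\ne0$.

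Fix $h\in A^1_+(Z)$ with $\mu(h)>0$. For $0<t\le1$ let $\|\cdot\|_t$ denote the Hodge norm of $\ell_t=\ell+th$ on $A(Z)$. Let $m$ denote one of the $\nu_j$, or a class $a(f)$ on $Y$. For small $\delta>0$ we have $\ell\pm\delta m\in\mathcal C$; in the second case use Lemma \ref{lem:semi}(iii) with the function $c\pm\delta f$. Then $\mu(\ell_t\pm\delta m)>0$ for all $t$. By Theorem \ref{thm:norm}, multiplication by $m$ is bounded in $\|\cdot\|_t$ uniformly in $t$. These classes $m$ span $A^1(Y)$. By Lemma \ref{lem:gen}, every fixed element of $A(Y)$ acts on $A(Z)$ with uniformly bounded norm. As $\|1\|_t^2=\deg\ell_t^n$ is bounded, $\|y\|_t$ is bounded for each $y\in A(Y)$.

Next, $\deg(\ell'+th)^n>0$ for $t>0$, so $\deg\ell^n\ge nc\int[\ell]^d>0$. Hence
\[
\|h\|_t^2=\frac{2\,(\deg h\ell_t^{n-1})^2}{\deg\ell_t^n}-\deg(h^2\ell_t^{n-2})
\]
stays bounded as $t\to0$. Since $\ell^rx=0$,
\[
\|x\|_t=\|\ell_t^rx\|_t=t\,\Bigl\|\sum_{j=0}^{r-1}\ell_t^j\ell^{r-1-j}x\,h\Bigr\|_t=O(t).
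\]
By (\ref{eq:dual}) we get $\deg(xy)=0$ for all $y\in A^{n-p}(Y)$. Taking $y=a(\eta)$ with $\eta$ closed, we find $[x]=0$, a contradiction.
\end{proof}

\section{Fibrations}

In this section and the next we have a morphism $\pi:Z\to Y$ of Tate schemes, and classes $\ell\in A^1_+(Y)$, $h\in A^1_+(Z)$. We put $\ell_t=\pi^*\ell+th$ and $\omega_t=\omega(\ell_t)$ for $0<t\le1$. Norms of forms are taken with respect to $\omega_t$. We write $q_t$ and $b_t$ for the forms $q_{\ell_t^r}$ and $b$ on $Z$. We will use two standard facts.
\begin{itemize}
\item A fixed form pulled back from $Y$ has pointwise norm $O(1)$. A fixed $(k,k)$-form on $Z$ has pointwise norm $O(t^{-k})$.
\item For a harmonic lift $\tilde u$, the form $\omega(\tilde u)$ is primitive. So its squared $L^2$ norm is $b_t(u,u)$ times a constant that depends only on $p$ and the dimension.
\end{itemize}

\begin{theorem}\label{thm:fib}
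Assume that $\pi$ is smooth, and that the cohomology of $Z(\C)$ surjects onto that of a fibre $F$. Then $\mu(\ell_t)\to\mu(\ell)$ as $t\to0^+$.
\end{theorem}

\begin{proof}
Let $L$ denote multiplication by $[\ell]$ on $H(Y)$. In each degree choose a $b$-orthonormal basis of eigenvectors $u$ for $\ell$, with eigenvalues $\kappa$ and lifts $x$ as in (\ref{eq:eig}). The vectors $L^ku$ $(0\le k<r)$ form a basis for $H(Y)$. Define linear maps $\sigma$ and $T$ by
\[
\sigma(L^ku)=(\ell-\kappa\ve)^kx,\qquad T(L^ku)=\kappa L^ku.
\]
Then $\sigma(z)$ lifts $z$, the map $T$ commutes with $L$, and
\begin{equation}\label{eq:sigma}
\ell\,\sigma(z)=\sigma(Lz)+\ve\,\sigma(Tz)\qquad(z\in H(Y)).
\end{equation}

Let $d'=\dim F$. Choose $\xi_i\in A^{k_i}(Z)$ whose classes restrict to a basis $\bar\xi_i$ for $H(F)$. On $V=H(Y)\otimes H(F)$ define
\[
\sigma_t(z\otimes\bar\xi_i)=t^{k_i}\,\xi_i\,\pi^*\sigma(z).
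\]
By the Leray--Hirsch theorem, $u\mapsto[\sigma_t(u)]$ identifies $V$ with $H(Z)$. The Poincar\'e pairing becomes $\langle\,,\rangle_t=t^{d'}(\langle\,,\rangle_0+O(t))$, where $\langle\,,\rangle_0$ is the pairing of $Y(\C)\times F$. Let $L_t$ denote the operator on $V$ given by $[\ell_t]$. Let $L_0=L\otimes1+1\otimes[h]|_F$, and write $T$ for $T\otimes1$. We claim that $L_t=L_0+O(t)$ and
\begin{equation}\label{eq:approx}
\ell_t\,\sigma_t(u)=\sigma_t(L_tu)+\ve\,\sigma_t(Tu)+a(\rho_t(u)),
\end{equation}
where $\rho_t(u)$ is linear in $u$ and has pointwise norm $O(t)$.

The contribution of $\pi^*\ell$ is given by (\ref{eq:sigma}). For that of $th$, write
\[
h\,\xi_i=\sum_j\xi_j\,\pi^*z_{ij}+a(\eta_i),\qquad z_{ij}\in A^{k_i+1-k_j}(Y),
\]
with $\eta_i$ of type $(k_i,k_i)$. Multiply by $t^{k_i+1}\pi^*\sigma(z)$. The terms with $k_j=k_i+1$ give $\sigma_t(z\otimes[h]\bar\xi_i)$. The term involving $\eta_i$ is $a$ applied to a form of norm $O(t)$. Each remaining term is a positive power of $t$ times $t^{k_j}\xi_j\pi^*(\sigma(z')+a(\eta'))$, for fixed $z'$ and $\eta'$ on $Y$. It contributes $O(t)$ to $L_t$ and to $\rho_t$. The claim follows.

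Let $u$ range over bounded vectors of degree $p$ with $L_t^ru=0$, where $r$ is now computed on $Z$. Iterate (\ref{eq:approx}) and use Definition \ref{def:q} with the lift $\sigma_t(u)$. The volume of $Z(\C)$ and the squared $L^2$ norm of $\omega(\tilde u)$ are both $O(t^{d'})$. So the Cauchy--Schwarz inequality gives
\[
q_t(u)=(-1)^p\sum_{k=0}^{r-1}\langle L_t^{r-1-k}TL_t^ku,\,u\rangle_t+O(t^{d'+1}).
\]
The operator $L_0$ comes from a K\"ahler class on $Y(\C)\times F$. Hence $\ker L_t^r$ converges to $\ker L_0^r$, and $t^{-d'}b_t$ converges to a positive definite form $b_0$. Since $T$ commutes with $L_0$, the form $t^{-d'}q_t$ converges to $r\,b_0(Tu,u)$. Thus the eigenvalues of $\ell_t$ converge to the eigenvalues of $T$ on the spaces $\ker L_0^r$. These are eigenvalues of $\ell$. Each eigenvalue of $\ell$ occurs, on a vector $u\otimes1$.
\end{proof}

\begin{corollary}\label{cor:fib}
With $\pi$ as in Theorem \ref{thm:fib}, the pull-back of a semi-Lefschetz class is semi-Lefschetz. Conversely, if $\ell\in A^1_+(Y)$ and $\pi^*\ell$ is semi-Lefschetz, then $\mu(\ell)\ge0$.
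\end{corollary}

\begin{proof}
Let $\nu$ be semi-Lefschetz, and choose a semi-Lefschetz $\ell'\in A^1_+(Y)$. For $c>0$, the class $\pi^*(\nu+c\ell')$ is semi-Lefschetz by Theorem \ref{thm:fib} and Lemma \ref{lem:semi}. Let $c\to0$. For the converse, apply Theorem \ref{thm:fib} with $h$ semi-Lefschetz.
\end{proof}

\section{Blow-ups}

\begin{theorem}\label{thm:blow}
Assume that $\pi$ is the blow-up of a closed Tate subscheme $S\subseteq Y$ of codimension $2$, and that $H(Y)\to H(S)$ is onto. Then $\mu(\ell_t)\to\min\{\mu(\ell),\mu(\ell|_S)\}$ as $t\to0^+$.
\end{theorem}

\begin{proof}
Forms on $S(\C)$ extend to $Y(\C)$, so $A(Y)\to A(S)$ is onto. Let $E$ denote the exceptional divisor. Choose a metric on $\mathcal O(E)$, with class $\hat E$, and let $g=-\log\|s_E\|^2$ for the canonical section $s_E$. We omit $\pi^*$ from the notation.

We have $H^p(Z)=H^p(Y)\oplus[E]\,H^{p-1}(S)$. The summands are orthogonal and stable under $[\ell]$, and the pairing on the second is minus that of $S$. So $[\ell]$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations on $H(Z)$.

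Fix $p$ with $r=n-2p\ge1$. The kernel of $[\ell]^r$ on $H^p(Z)$ has a basis $u_j$, orthonormal for the form $b$ of $[\ell]$, made from the eigenvectors of $\ell$ in degree $p$ and those of $\ell|_S$ in degree $p-1$. Let $\kappa_j$ denote the corresponding eigenvalues. By (\ref{eq:eig}), each $u_j$ has a lift $x_j$ of one of two kinds:
\begin{enumerate}
\item $x_j\in A^p(Y)$ and $(\ell-\kappa_j\ve)^rx_j=0$;
\item $x_j=\hat Ey_j$ with $y_j\in A^{p-1}(Y)$, and $(\ell-\kappa_j\ve)^ry_j$ restricts to zero on $S$.
\end{enumerate}
For small $t$, the kernel of $[\ell_t]^r$ has a basis $u_j(t)=u_j+O(t)$. Choose lifts $x_j(t)=x_j+O(t)$ in a fixed finite-dimensional space. The classes $\ell_t^rx_j(t)$ and $\ell^rx_j$ both lie in the image of $a$. Therefore
\begin{equation}\label{eq:three}
\ell_t^rx_j(t)=r\kappa_j\,\ve\,\ell^{r-1}x_j+(\ell-\kappa_j\ve)^rx_j+a(t\gamma_j(t)),
\end{equation}
where $\gamma_j(t)$ is bounded in a fixed finite-dimensional space of smooth forms.

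Let $\tilde u$ denote a harmonic lift of $u_k(t)$, and put $\alpha_t=\omega(\tilde u)$. The $L^2$ norm of $\alpha_t$ is bounded. We pair each term of (\ref{eq:three}) with $(-1)^p\tilde u$. The first term gives $r\kappa_j\delta_{jk}+O(t)$.

Consider the third term. The differential of $\pi$ has rank at least $d-1$ everywhere. So the eigenvalues of $\omega_t$ relative to $\omega(h)$ are bounded above, and all but the smallest are bounded away from zero. The smallest, say $\tau$, is at least $t$. A fixed smooth form has squared pointwise norm $O(\tau^{-2})$, and the volume density is $O(\tau)$. Hence its $L^2$ norm is $O(t^{-1/2})$. The third term therefore gives $O(t^{1/2})$.

The second term is zero in case (i). In case (ii), apply (\ref{eq:div}) to $s_E$. The contribution of $E$ vanishes, since $E$ maps to $S$. As $\omega_t^r\alpha_t=0$, what remains is
\[
\pm\int g\,\omega(y_j)\,\bigl(\omega(\ell)^r-\omega_t^r\bigr)\,\alpha_t.
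\]
The forms $\omega(y_j)$ and $\omega(\ell)^r-\omega_t^r$ have uniformly bounded pointwise norms, and the norm of the latter tends to zero off $E$. Also $g$ is square integrable, and the volume forms are uniformly bounded. By the Cauchy--Schwarz inequality and dominated convergence, the integral tends to zero.

We have shown that $q_t(u_j(t),u_k(t))\to r\kappa_j\delta_{jk}$. Since $b_t(u_j(t),u_k(t))\to\delta_{jk}$, the eigenvalues of $\ell_t$ converge to the $\kappa_j$.
\end{proof}

\begin{corollary}\label{cor:blow}
With $\pi$ as in Theorem \ref{thm:blow}, assume that $\nu\in A^1(Y)$ and $\nu|_S$ are semi-Lefschetz. Then $\pi^*\nu$ is semi-Lefschetz.
\end{corollary}

\begin{proof}
Argue as for Corollary \ref{cor:fib}. Add a large multiple of $\ve$ to $\ell'$, so that $\ell'|_S$ is also semi-Lefschetz.
\end{proof}

\section{Galleries}

In this section we assume that $G$ has no factor of type $G_2$. A class in $A^1(G/B)$ is called {\it small} whenever it comes from a metric on some $\cL_\lambda$, with $\lambda$ dominant, that has semipositive curvature and satisfies $\|s_w\|\le1$ for all $w\in W$. Each $\hat\lambda$ is small.

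For a node $i$ of the Dynkin diagram, two points of $G/B$ are {\it $i$-adjacent} whenever they have the same image modulo the minimal parabolic subgroup of type $i$. Given a word $\math# i=(i_1,\ldots,i_N)$, let $Z(\mathbf i)\subseteq(G/B)^N$ denote the scheme of galleries $F_1,\ldots,F_N$. Here $F_0$ is the base point, and $F_{k-1},F_k$ are $i_k$-adjacent. Let $\pi_k$ send a gallery to $F_k$. We recall some properties of this Bott--Samelson scheme \cite[II.13]{Ja}.
\begin{itemize}
\item It is an iterated $\mathbb P^1$-bundle. Its cohomology is generated by the classes $[\pi_k^*\hat\varpi_{i_k}]$, where the $\varpi_i$ are the fundamental weights.
\item The divisor $D_j=\{F_j=F_{j-1}\}$ is the scheme of the word with the $j$th letter deleted.
\item If $\mathbf i$ is a reduced word for $w$, then $\pi_N$ maps the complement of the $D_j$ isomorphically onto $BwB/B$.
\end{itemize}
Call $\mathbf i$ {\it good} whenever $\pi_N^*\nu$ is semi-Lefschetz for every small $\nu$. The empty word is good, because $\nu$ restricts at the base point to $-\log\|s_1\|^2\,\ve$.

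In the next two lemmas, $\mathbf i$ has length $N\ge1$ and all shorter words are assumed to be good. By Corollary \ref{cor:fib}, $\pi_k^*\nu$ is then semi-Lefschetz on $Z(\mathbf i)$ for all $k<N$ and all small $\nu$.

\begin{lemma}\label{lem:red}
If $\mathbf i$ is reduced, or has two equal consecutive letters, then $\mathbf i$ is good.
\end{lemma}

\begin{proof}
Suppose $i_k=i_{k+1}$. Forgetting $F_k$ makes $Z(\mathbf i)$ a $\mathbb P^1$-bundle over the scheme of a shorter word, with the same last flag. So Corollary \ref{cor:fib} applies.

Suppose $\mathbf i$ is a reduced word for $w$. Let $\rho=\sum\varpi_i$ and $h=\sum_{k=1}^N\pi_k^*\hat\rho$, so that $h\in A^1_+$. Let $\nu$ be small and put $\ell=\pi_N^*\nu+th$ with $t>0$. By Lemma \ref{lem:semi} it suffices to show $\mu(\ell)\ge0$. Suppose that $\mu(\ell)<0$, and let $\Lambda$ denote a supporting functional at $\ell$.

Every summand of $\ell$ is semi-Lefschetz on each $D_j$, so $\mu(\ell|_{D_j})\ge0>\mu(\ell)$. For any small class, the section $s_w$ has norm at most $1$ and does not vanish on $BwB/B$. So the divisor of $\pi_N^*s_w$ is a nonnegative combination of the $D_j$. By Lemma \ref{lem:supp}(iii), $\Lambda$ is nonnegative on $\pi_N^*\nu$ and on $\pi_N^*\hat\rho$. It is also nonnegative on $\pi_k^*\hat\rho$ for $k<N$. Thus $\mu(\ell)=\Lambda(\ell)\ge0$, a contradiction.
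\end{proof}

\begin{lemma}\label{lem:braid}
Let $\mathbf i'$ be obtained from $\mathbf i$ by a braid move. If $\mathbf i'$ is good, then so is $\mathbf i$.
\end{lemma}

\begin{proof}
Let $i,j$ denote the two letters involved. If they commute, the two schemes are isomorphic by a map that preserves the last flag. So assume that $i,j$ span a diagram of type $A_2$ or $B_2$.

Let $Y$ denote the scheme obtained by forgetting the flags strictly inside the braid segment. The two flags at the ends of the segment are only required to agree modulo the parabolic subgroup of type $\{i,j\}$. Both $Z(\mathbf i)$ and $Z(\mathbf i')$ map birationally to $Y$. The scheme $Y$ is an iterated projective bundle.

Consider the classes $\pi_k^*\hat\lambda$ for the flags $F_k$ retained on $Y$. They span $H^1(Y)$, and a sum of them lies in $A^1_+(Y)$. They are semi-Lefschetz on $Z(\mathbf i')$. By Theorem \ref{thm:down}, applied to $Z(\mathbf i')\to Y$, the class $\pi_N^*\nu$ is semi-Lefschetz on $Y$ for every small $\nu$.

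We now factor $Z(\mathbf i)\to Y$ into blow-ups. In the rank two geometry of $\{i,j\}$, a flag is a point $x$ on a line $l$. For $A_2$ these lie in $\mathbb P^2$. For $B_2$ they lie in a symplectic $\mathbb P^3$, and the lines are isotropic. Say that $i$ moves the point and $j$ moves the line, and let $(x_0,l_0)$ denote the flag at the start of the segment. Number the successive new points $x_1,x_2$ and the new lines $l_1,l_2$. By duality, for $A_2$ it is enough to treat $iji$. We forget the inner data in the order shown.
\[
\begin{array}{c|c|c|c}
\text{segment}&\text{datum forgotten}&\text{centre}&\text{segment of the centre}\\ \hline
iji&x_1\in l_0\cap l_1&l_1=l_0&i\\ \hline
ijij&l_1\ni x_1,x_2&x_2=x_1&ij\\
&x_1\in l_0\cap x_2^\perp&x_2\in l_0&ij\\ \hline
jiji&l_1\ni x_0,x_1&x_1=x_0&ji\\
&x_1\in l_2\cap x_0^\perp&x_0\in l_2&ji
\end{array}
\]
When $l_1$ is forgotten, its two points are only required to be orthogonal. The intermediate scheme is again an iterated projective bundle.

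In each row the forgotten datum is a line in a rank two bundle, subject to one linear condition. For $l_1$ the bundle is $x^\perp/x$, where $x$ is the first of its two points. For $x_1$ it is the bundle underlying $l_0$ or $l_2$. The condition vanishes identically exactly on the subscheme in the third column, which is smooth of codimension $2$. So each forgetful map is the blow-up of that subscheme.

Each centre $S$ is the scheme of the shorter word obtained by substituting the last column for the segment, and it has the same last flag. Hence $\pi_N^*\nu$ is semi-Lefschetz on $S$. The substituted segment has distinct letters, so the generators of $H(S)$ belonging to it are pulled back from the flag at its end. Thus all generators of $H(S)$ come from $Y$. Applying Corollary \ref{cor:blow} once or twice, we find that $\pi_N^*\nu$ is semi-Lefschetz on $Z(\mathbf i)$.
\end{proof}

\begin{theorem}\label{thm:good}
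Every word is good, and every small class on $G/B$ is semi-Lefschetz.
\end{theorem}

\begin{proof}
By Tits' theorem \cite[Theorem 3.3.1]{BB}, a word that is not reduced can be transformed by braid moves into a word with two equal consecutive letters. The first assertion follows by induction on the length, using Lemmas \ref{lem:red} and \ref{lem:braid}.

Let $\mathbf i$ denote a reduced word for the longest element of $W$, so that $\pi_N:Z(\mathbf i)\to G/B$ is birational. The classes $[\hat\lambda]$ span $H^1(G/B)$, they generate the cohomology ring, and $\hat\rho\in A^1_+$. Theorem \ref{thm:down} gives the second assertion.
\end{proof}

\section{The proofs of the main theorems}

\begin{lemma}\label{lem:pos}
Let $\ell\in A^1_+(G/P)$ denote the class of an ample hermitian line bundle that satisfies condition (i) or (ii) of Theorem \ref{thm:main2}. Then $\mu(\ell)>0$.
\end{lemma}

\begin{proof}
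Assume (ii). The pull-back of $\ell$ to $G/B$ is small. By Theorem \ref{thm:good} and Corollary \ref{cor:fib}, $\mu(\ell)\ge0$. Let $\Lambda$ denote a supporting functional at $\ell$, with form $\mathfrak m$ as in Lemma \ref{lem:supp}(i).

The curvature is positive, so no $\|s_w\|$ equals $1$ on a nonempty open set. Hence the open set $U$ where all $\|s_w\|<1$ is dense. Choose a smooth $f\ge0$ with compact support in $U$ and $\int f\,\mathfrak m>0$. For small $\delta>0$, the class $\ell-\delta a(f)$ still lies in $A^1_+$ and satisfies (ii). Therefore
\[
\mu(\ell)=\Lambda(\ell)>\Lambda(\ell-\delta a(f))\ge\mu(\ell-\delta a(f))\ge0.
\]

Now assume (i). Let $P_i$ denote the maximal parabolic subgroup belonging to $\varpi_i$, and let $\mu_i$ denote the value of $\mu(\hat\varpi_i)$ on $G/P_i$. This is a flag variety of a simple factor of $G$. If that factor is not of type $G_2$, then $\mu_i>0$ by the case just treated.

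If it is of type $G_2$, then every $H^p(G/P_i)$ has dimension at most one. So $\hat\varpi_i$ has eigenvalues only in degree $0$, and $\mu_i$ is a positive multiple of $\deg\hat\varpi_i^{\,n}$. The sections $s_w$ have norm at most $1$ and no common zero, so every effective cycle has nonnegative height \cite[Proposition 3.2.4]{BGS}. Now $\deg\hat\varpi_i^{\,n}$ is the height of the divisor of $s_1$ plus a positive integral. So again $\mu_i>0$.

Write the weight of the bundle as $\lambda=\sum\lambda_i\varpi_i$, summed over the $i$ with $P\subseteq P_i$. All these $\lambda_i$ are positive. By Corollary \ref{cor:fib}, applied to $G/P\to G/P_i$, each class $\hat\varpi_i-\mu_i\ve$ is semi-Lefschetz on $G/P$. We have $\ell=\hat\lambda+a(f)$ with $f\ge0$. By Lemma \ref{lem:semi},
\begin{equation}\label{eq:bound}
\mu(\ell)\ge\sum_i\lambda_i\mu_i>0.
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:main2}]
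Over $O$, the conclusions of Theorem \ref{thm:main2} follow from Lemma \ref{lem:pos} and Theorem \ref{thm:mix}. Complex conjugation acts on $A(X_O)$ by an algebra automorphism. Pull-back identifies $\CH^*(X)_\R$ with the fixed subalgebra, and multiplies degrees by $2$. The classes $\ell_i$ are fixed. So the bijection restricts to the fixed subspaces, and the inequality holds there. Theorem \ref{thm:main} is the case in which all the $\ell_i$ equal $\hat\lambda$.
\end{proof}

\section{Remarks}

The number $\mu(\ell)$ measures how far the metric can be scaled. The class $\ell-c\ve$ is Lefschetz for $c<\mu(\ell)$, and by (\ref{eq:eig}) it is not Lefschetz for $c=\mu(\ell)$. The results of \cite{KM,Ta} give the Lefschetz property for $c$ sufficiently negative. The bound (\ref{eq:bound}) shows that for the standard metric it holds up to a positive value of $c$, which grows at least linearly with $\lambda$.

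Theorem \ref{thm:good} has a further consequence when $G$ has no factor of type $G_2$. On any Bott--Samelson scheme, reduced or not, the class $c\ve+\sum_k\pi_k^*\hat\lambda_k$ is Lefschetz whenever $c>0$ and the weights $\lambda_k$ are regular dominant.

Our argument uses the extremal sections in an essential way. It does not prove the conjectures for every arithmetically ample metric on a flag variety. It also does not apply to varieties that carry homologically trivial cycles of infinite order.

\begin{thebibliography}{99}

\bibitem{AHL} O. Amini, J. Huh, and M. Larson. A decomposition theorem for Lefschetz modules. arXiv:2511.02026.

\bibitem{BB} A. Bj\"orner and F. Brenti. {\em Combinatorics of Coxeter groups}. Springer, 2005.

\bibitem{BGS} J.-B. Bost, H. Gillet, and C. Soul\'e. Heights of projective varieties and positive Green forms. {\em J. Amer. Math. Soc.} 7 (1994).

\bibitem{dCM} M. A. de Cataldo and L. Migliorini. The hard Lefschetz theorem and the topology of semismall maps. {\em Ann. Sci. \'Ecole Norm. Sup.} 35 (2002).

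\bibitem{Cat} E. Cattani. Mixed Lefschetz theorems and Hodge--Riemann bilinear relations. {\em Int. Math. Res. Not.} (2008).

\bibitem{CK} E. Cattani and A. Kaplan. Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure. {\em Invent. Math.} 67 (1982).

\bibitem{CT} J. S. Caughman and T. S. Terada. Proof of the Kresch--Tamvakis conjecture. {\em Proc. Amer. Math. Soc.} 152 (2024).

\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en. The mixed Hodge--Riemann bilinear relations for compact K\"ahler manifolds. {\em Geom. Funct. Anal.} 16 (2006).

\bibitem{EW} B. Elias and G. Williamson. The Hodge theory of Soergel bimodules. {\em Ann. of Math.} 180 (2014).

\bibitem{Fa} G. Faltings. Calculus on arithmetic surfaces. {\em Ann. of Math.} 119 (1984).

\bibitem{GS1} H. Gillet and C. Soul\'e. Arithmetic intersection theory. {\em Publ. Math. IH\'ES} 72 (1990).

\bibitem{GS2} H. Gillet and C. Soul\'e. Arithmetic analogs of the standard conjectures. In {\em Motives}, Proc. Sympos. Pure Math. 55, Part 1. Amer. Math. Soc., 1994.

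\bibitem{Hr} P. Hriljac. Heights and Arakelov's intersection theory. {\em Amer. J. Math.} 107 (1985).

\bibitem{Ja} J. C. Jantzen. {\em Representations of algebraic groups}, second edition. Amer. Math. Soc., 2003.

\bibitem{KK} M. Kashiwara and T. Kawai. The Poincar\'e lemma for variations of polarized Hodge structure. {\em Publ. Res. Inst. Math. Sci.} 23 (1987).

\bibitem{KT} A. Kresch and H. Tamvakis. Standard conjectures for the arithmetic Grassmannian $G(2,N)$ and Racah polynomials. {\em Duke Math. J.} 110 (2001), 359--376.

\bibitem{Ku} K. K\"unnemann. Some remarks on the arithmetic Hodge index conjecture. {\em Compositio Math.} 99 (1995).

\bibitem{KM} K. K\"unnemann and V. Maillot. Th\'eor\`emes de Lefschetz et de Hodge arithm\'etiques pour les vari\'et\'es admettant une d\'ecomposition cellulaire. In {\em Regulators in Analysis, Geometry and Number Theory}. Birkh\"auser, 2000.

\bibitem{McM} P. McMullen. On simple polytopes. {\em Invent. Math.} 113 (1993).

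\bibitem{Mo} A. Moriwaki. Hodge index theorem for arithmetic cycles of codimension one. {\em Math. Res. Lett.} 3 (1996).

\bibitem{Ta} Y. Takeda. A relation between standard conjectures and their arithmetic analogues. {\em Kodai Math. J.} 21 (1998), 249--258.

\bibitem{Ter} P. Terwilliger. Leonard pairs from 24 points of view. {\em Rocky Mountain J. Math.} 32 (2002). arXiv:math/0406577.

\bibitem{Ti} V. A. Timorin. Mixed Hodge--Riemann bilinear relations in a linear context. {\em Funct. Anal. Appl.} 32 (1998).

\end{thebibliography}
\end{document}
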